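\documentclass[reqno,10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gon}{\mathfrak{n}}
\newcommand{\Exp}{\mathop{\mathbb{E}}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Correlations of Multiplicative Functions Along Beatty Sequences}
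\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For multiplicative functions $f_1,\dots,f_k:\bN\to[-1,1]$ and positive $\alpha_i$ with $1,\alpha_1,\dots,\alpha_k$ linearly independent over $\bQ$, we prove that the logarithmic mean of
$$f_1(\fl{\alpha_1n})\cdots f_k(\fl{\alpha_kn})$$
is the product of the mean values of the $f_i$. This settles a conjecture of Frantzikinakis. For the Liouville function, the mean vanishes as soon as one slope is rationally independent of the others, and for arbitrary slopes when $k$ is odd. Both statements allow a nilsequence weight.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The Liouville function $\lambda$ is the completely multiplicative function equal to $-1$ at every prime. Chowla's conjecture predicts that $\lambda(n+h_1)\cdots\lambda(n+h_k)$ has mean zero for distinct shifts $h_i$. With logarithmic weights, this was proved for $k=2$ by Tao \cite{T16} and for odd $k$ by Tao and Ter\"av\"ainen \cite{TT18,TT19}. A recent preprint \cite{O26} removes the weights when $k=2$. Twists of such correlations by deterministic sequences were studied by Frantzikinakis and Host \cite{FH18,FH21}.

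These results concern affine forms with integer coefficients. For irrational slopes there is the following problem of Frantzikinakis \cite{F20}, stated as a conjecture in \cite{TW23}. Recall that a multiplicative $f:\bN\to[-1,1]$ has a mean value $\mathfrak m(f)$, by Wirsing's theorem.

\begin{conjecture}\label{Conj}
Let $\alpha_1,\dots,\alpha_k>0$ be such that $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\bQ$. For all multiplicative $f_1,\dots,f_k:\bN\to[-1,1]$,
$$\lim_{N\to\infty}\frac1{\log N}\sum_{n\leq N}\frac1n\prod_{i=1}^kf_i(\fl{\alpha_in})=\prod_{i=1}^k\mathfrak m(f_i).$$
\end{conjecture}

The closest earlier work is that of Ter\"av\"ainen and Walker \cite{TW23}. They proved the case $k=2$, and showed that $\lambda(\fl{\alpha_1n})\lambda(\fl{\alpha_2n})$ has logarithmic mean zero whenever $\alpha_1/\alpha_2\notin\bQ$. For $k\geq3$, under independence assumptions on the slopes, they bounded the Liouville correlation away from $1$ in absolute value. To our knowledge, the conjecture has remained open for every $k\geq3$.

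We prove it as a consequence of a more general theorem. A {\bf generalized polynomial} is a function built from real polynomials by sums, products and integer parts. A {\bf generalized Beatty sequence of slope $\alpha>0$} is a generalized polynomial $a:\bZ\to\bZ$ with $a(n)-\alpha n$ bounded. Examples are $\fl{\alpha n+\beta}$, $\fl{\sqrt2\fl{\sqrt3n}}$ and $\fl{\alpha n+5\{\beta n^2\}}$. A {\bf nilsequence} is a sequence $w(n)=F(b^nx)$, where $G_0$ is a connected, simply connected nilpotent Lie group with a lattice $\Gamma_0$, $b\in G_0$, $x\in G_0/\Gamma_0$ and $F\in C(G_0/\Gamma_0)$. A $1$-bounded multiplicative function $f$ is {\bf non-pretentious} if, for every Dirichlet character $\chi$,
$$\lim_{X\to\infty}\ \inf_{|t|\leq X}\ \sum_{p\leq X}\frac{1-\operatorname{Re}f(p)\chi(p)p^{it}}p=\infty.$$
The Liouville and M\"obius functions are non-pretentious.

Our main result is the following.

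\begin{theorem}\label{ThmMain}
Let $a_1,\dots,a_k$ be generalized Beatty sequences of slopes $\alpha_1,\dots,\alpha_k$, let $f_1,\dots,f_k$ be $1$-bounded multiplicative functions, and let $w$ be a nilsequence. Assume one of the following:
\begin{enumerate}[(i)]
\item $f_1$ is non-pretentious, and $\alpha_1$ is not in the $\bQ$-span of $\alpha_2,\dots,\alpha_k$;
\item there is $z\neq1$ such that $f_1(p)\cdots f_k(p)=z$ for all primes $p$.
\end{enumerate}
Then
\begin{equation}\label{EqMain}
\lim_{N\to\infty}\frac1{\log N}\sum_{n\leq N}\frac{w(n)}n\prod_{i=1}^kf_i(a_i(n))=0.
\end{equation}
\end{theorem}

In (i), the slopes $\alpha_2,\dots,\alpha_k$ may satisfy any relations. For instance, it applies to $\lambda(\fl{\sqrt2n})\lambda(n+1)\cdots\lambda(n+k)$ for every $k$. Case (ii) covers every Liouville or M\"obius correlation of odd order, with no condition on the slopes.

\begin{corollary}\label{CorConj}
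Conjecture \ref{Conj} is true for every $k$.
\end{corollary}

Expanding $\prod_i\frac12(1\pm\lambda(a_i(n)))$ gives:

\begin{corollary}
Suppose that the slopes of $a_1,\dots,a_k$ are linearly independent over $\bQ$, or that $k=3$ and their pairwise ratios are irrational. Then $(\lambda(a_i(n)))_{i\leq k}$ takes each value in $\{\pm1\}^k$ on a set of logarithmic density $2^{-k}$.
\end{corollary}

The method also applies to the largest prime factor $P^+(n)$. Let $\rho$ be the Dickman function.

\begin{theorem}\label{ThmDickman}
Let $\alpha_1,\dots,\alpha_k$ be as in Conjecture \ref{Conj}, and let $0<\theta_i\leq1$. The set of $n$ with $P^+(\fl{\alpha_in})\leq n^{\theta_i}$ for all $i$ has logarithmic density $\prod_i\rho(1/\theta_i)$. Each strict ordering of the numbers $P^+(\fl{\alpha_in})$ occurs with logarithmic density $1/k!$.
\end{theorem}

\begin{remark}
Some hypothesis is needed in Theorem \ref{ThmMain}, as $\lambda(a(n))\lambda(2a(n))=-1$ for large $n$. We do not treat Liouville correlations of even order in which every slope lies in the span of the others. There our method seems to require local uniformity of $\lambda$ on intervals of arbitrarily slowly growing length; see \cite{P26} for that problem. Nor do we remove the logarithmic weights.
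\end{remark}

The plan of the proof has a loose parallel in the work of He and Wang \cite{HW19} on nilsequences in short intervals. They view a short orbit as one fiber of a polynomial map in two variables, so that the pieces attached to different primes are described by a single structure. Fiber averages then form a major arc term, which is controlled by \cite{MRT15}, and the rest is removed by averaging over primes. Our map in two variables is $(t,s)\mapsto b^{ts}$, read at $s=1/p$, where $b$ records both the weight and the slopes. After the preliminaries of Section \ref{SecBack}, we show in Section \ref{SecLift} that all these orbits lie on finite covers of one nilmanifold, and that the covers are independent for different primes. Section \ref{SecSep} defines the major arc term by averaging over the fibers of a cover. In that term, the rounding error of $\fl{\alpha_1n}$ has been spread over an interval of length comparable to $p$. It is estimated in Section \ref{SecMajor}. A bilinear treatment of the minor arc would double the number of multiplicative factors. In Section \ref{SecMinor} we use instead the entropy decrement argument of \cite{T16}, in a conditional form modeled on \cite{TT19}. Section \ref{SecFinal} completes the proofs. For case (ii), the comparison of primes with products of two primes is taken from \cite{TT18}.

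\begin{notation}
The following conventions are used throughout.
\begin{itemize}
\item $[H]=\{1,\dots,H\}$, $e(u)=e^{2\pi iu}$, and $p,q$ denote primes. Arithmetic functions are extended by $0$ to $n\leq0$.
\item $\Exp^{\log}_{p\leq P}$ is the average over primes $p\leq P$ with weights $1/p$.
\item We fix a non-principal ultrafilter $\cU$ on $\bN$. For bounded measurable $A$, put
$$\Exp_tA(t)=\lim_{N\to\cU}\frac1{\log N}\int_1^NA(t)\frac{dt}t.$$
This mean is invariant under $t\mapsto ut+v$ for $u>0$. By partial summation, $|\Exp_tA|\leq\limsup_N|\frac1N\int_1^NA|$.
\item As $\cU$ is arbitrary, a bounded sequence $A(n)$ has logarithmic mean zero once we show that $\Exp_tA(\fl t)=0$.
\end{itemize}
\end{notation}

\section{Background on nilmanifolds and multiplicative functions}\label{SecBack}

Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. We use two standard facts. First, a one-parameter subgroup acts uniquely ergodically on $G/\Gamma$ if it acts ergodically on the torus $G/[G,G]\Gamma$ \cite{AGH63}. Second, $\log\Gamma$ spans a rational form of the Lie algebra, and contains an additive lattice of full rank in that rational form \cite[Chapter 5]{CG90}.

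\begin{lemma}\label{LemBL}
Let $B$ be a level set of a bounded map $\bZ\to\bZ^k$ whose coordinates are generalized polynomials. For each $\epsilon>0$ there is a nilsequence $w$ with $\limsup_N\frac1N\sum_{n\leq N}|1_B(n)-w(n)|\leq\epsilon$.
\end{lemma}

\begin{proof}
By \cite[Theorem A]{BL07}, the map is obtained by evaluating a piecewise polynomial function along an orbit of an ergodic translation of a compact nilmanifold. The level sets of that function have null boundary, so their indicators lie between continuous functions with close integrals. The translation is uniquely ergodic, and the system embeds in one given by a connected, simply connected group \cite{L05}. The lemma follows.
\end{proof}

We need three arithmetic results, each in a qualitative form.

\begin{theorem}[{\cite[Theorem 1.7]{MRT15}}]\label{ThmMRT}
If $f$ is non-pretentious, then for every $\theta\in\bR$,
$$\lim_{H\to\infty}\limsup_{N\to\infty}\frac1{HN}\sum_{n\leq N}\Big|\sum_{h\leq H}f(n+h)e(\theta h)\Big|=0.$$
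\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{MR16}}]\label{ThmMR}
With the supremum over multiplicative $f:\bN\to[-1,1]$,
$$\lim_{H\to\infty}\limsup_{X\to\infty}\sup_f\frac1X\sum_{X<n\leq2X}\Big|\frac1H\sum_{h\leq H}f(n+h)-\frac1X\sum_{X<m\leq2X}f(m)\Big|=0.$$
\end{theorem}

For finitely supported $\theta:\bZ\to\bR$ and $l\in\bZ^j$, put
$$\Delta_l\theta(d)=\prod_{\omega\in\{0,1\}^j}\theta(d+\omega\cdot l),\qquad\|\theta\|_{(j)}^{2^j}=\sum_{d\in\bZ}\sum_{l\in\bZ^j}\Delta_l\theta(d).$$
Let $\Lambda$ be the von Mangoldt function, and let $\Lambda_R(d)=\prod_{p<R}\frac p{p-1}1_{p\nmid d}$. The next statement is due to Green, Tao and Ziegler \cite{GT10,GT12,GTZ12}. In this form it follows from \cite[Theorem 1.4]{TT21} and the triangle inequality.

\begin{theorem}\label{ThmGTZ}
For every $j\geq2$,
$$\lim_{R\to\infty}\limsup_{P\to\infty}P^{-(j+1)/2^j}\big\|(\Lambda-\Lambda_R)1_{(P,2P]}\big\|_{(j)}=0.$$
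\end{theorem}

\section{A common nilmanifold for the 2-parameter orbit}\label{SecLift}

Let $\gon=\gon_1\oplus\cdots\oplus\gon_s$ be the free $s$-step nilpotent real Lie algebra on $r$ generators, with its usual rational structure and $\gon_1=\bR^r$. The Baker--Campbell--Hausdorff product turns $\gon$ into a Lie group $G$, whose Haar measure is Lebesgue measure. The projection $\pi:G\to\bR^r$ is a homomorphism with kernel $G'=[G,G]$. For $u>0$, multiplication by $u^j$ on each $\gon_j$ defines an automorphism $\delta_u$ of $G$. Its Jacobian is $u^D$, where $D=\sum_jj\dim\gon_j$.

The $j$-th component of a product $xy$ is $x_j+y_j$ plus a rational polynomial in the lower components. So, starting from $\Gamma_1=\bZ^r$, we can successively choose rational lattices $\Gamma_j\subset\gon_j$ such that $\Gamma=\Gamma_1\oplus\cdots\oplus\Gamma_s$ is a subgroup of $G$. By the same triangular form, a product $\cD$ of fundamental parallelepipeds of the $\Gamma_j$ is a fundamental domain for $\Gamma$, acting on either side. We give each parallelepiped volume $1$. For $d\in\bN$, the group $\delta_d\Gamma$ is a subgroup of $\Gamma$ of index $d^D$.

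Let $\xi\in\bR^r=\gon_1$ have $\bQ$-linearly independent coordinates, and put $u_t=\exp(t\xi)$. Then
\begin{equation}\label{EqTwoPar}u_{t/d}=\delta_{1/d}(u_t).\end{equation}
Thus the slowed orbit $u_{t/d}\Gamma$ is determined by the point $u_t\delta_d\Gamma$ of the cover $G/\delta_d\Gamma$ of $G/\Gamma$.

\begin{lemma}\label{LemIndep}
Let $\widehat Y$ be the compact space of tuples $(y,(y_p)_p)$, where $y\in G/\Gamma$ and each $y_p\in G/\delta_p\Gamma$ lies over $y$. Under $\Exp_t$, the orbit $(u_t\Gamma,(u_t\delta_p\Gamma)_p)$ is equidistributed for the following measure on $\widehat Y$: the point $y$ has Haar distribution and, given $y$, the $y_p$ are independent and uniform in their fibers.
\end{lemma}

\begin{proof}
Take a finite set of primes, and let $\Gamma^*$ be the intersection of the corresponding groups $\delta_p\Gamma$. The map $\Gamma/\Gamma^*\to\prod_p\Gamma/\delta_p\Gamma$ is injective. It is bijective because $[\Gamma:\Gamma^*]$ is divisible by each $p^D$. The lattice $\pi(\Gamma^*)$ has finite index in $\bZ^r$, so $t\xi$ is ergodic on $\bR^r/\pi(\Gamma^*)$. Hence $u_t$ is uniquely ergodic on $G/\Gamma^*$.
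\end{proof}

Suppose $L_1,\dots,L_k$ are integer linear forms on $\bR^r$ with $L_i(\xi)=\alpha_i>0$. For $1$-bounded functions $f_i$, $\varphi\in C_c^\infty(G)$ and $c\in\bZ^k$, define
\begin{equation}\label{EqC}
C(\varphi,c)=\Exp_t\sum_{g\in u_t\Gamma}\varphi(g)\prod_{i=1}^kf_i\big(\alpha_it-L_i\pi(g)+c_i\big).
\end{equation}
The arguments of the $f_i$ are integers, since $\alpha_it-L_i\pi(u_t\gamma)=-L_i\pi(\gamma)$. The inner sum has a bounded number of non-zero terms.

\begin{proposition}\label{PropLift}
Let $\alpha_1,\dots,\alpha_k>0$ and let $w$ be a nilsequence. One can choose $G,\Gamma,\xi$ and $L_1,\dots,L_k$ as above with the following property. If $f_1,\dots,f_k$ are $1$-bounded and $C(\varphi,c)=0$ for all $\varphi$ and $c$, then
\begin{equation}\label{EqLift}\Exp_tw(\fl t)\prod_if_i\big(\fl{\alpha_i\fl t}+h_i\big)=0\qquad\text{for all }h\in\bZ^k.\end{equation}
If $\alpha_1$ is not in the $\bQ$-span of $\alpha_2,\dots,\alpha_k$, one can arrange in addition that
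\begin{equation}\label{EqFree}L_1(v)=Mv_1\text{ for some }M\in\bN,\qquad L_2,\dots,L_k\text{ do not involve }v_1.\end{equation}
One can take $M=1$ if $w=1$ and $1,\alpha_1,\dots,\alpha_k$ are linearly independent.
\end{proposition}

\begin{proof}
After conjugating $b$ and translating $F$, we have $w(n)=F(b^n\Gamma_0)$. Consider the $\bQ$-vector space spanned by $1$, the $\alpha_i$, and the coordinates of $\log b$ in a rational basis. Let $\xi_1,\dots,\xi_r$ be a basis of this space. If $\alpha_1$ is independent of the other slopes, take $\xi_1=\alpha_1$ and let $\xi_2,\dots,\xi_r$ contain a basis of the span of $\alpha_2,\dots,\alpha_k$.

Write $\log b=\sum_l\xi_lV_l$ with rational vectors $V_l$, and let $s$ be at least the step of $G_0$. Sending the generators of $\gon$ to the $V_l$ defines a rational homomorphism $\psi:G\to G_0$ with $\psi(u_t)=b^t$. Now replace $\xi$ by $\xi/M$ and $\psi$ by $\psi\circ\delta_M$, where $M$ is sufficiently divisible. Then $\psi(\Gamma)\subset\Gamma_0$, and there are integer linear forms with $L_0(\xi)=1$ and $L_i(\xi)=\alpha_i$. Property \eqref{EqFree} holds when required. In the last case of the proposition, simply take $G=\bR^{k+1}$ and $\xi=(\alpha_1,\dots,\alpha_k,1)$.

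Given $t$, let $g$ be the unique point of $u_t\Gamma\cap\cD$. Then $\{t\}=\tau(g)$, where $\tau(g)=\{L_0\pi(g)\}$. Consequently
\begin{align*}
w(\fl t)&=F\big(b^{-\tau(g)}\psi(g)\Gamma_0\big),\\
\fl{\alpha_i\fl t}&=\alpha_it-L_i\pi(g)+\fl{L_i\pi(g)-\alpha_i\tau(g)}.
\end{align*}
The first right-hand side and the last integer part are bounded functions of $g\in\cD$, continuous outside finitely many hyperplanes. Splitting $\cD$ by the values of these integer parts writes the left side of \eqref{EqLift} as a finite sum of expressions \eqref{EqC}, with Riemann integrable $\varphi$ of bounded support.

For such $\varphi$ and any $\epsilon>0$, there are $\varphi',\varphi''\in C_c^\infty(G)$ with $|\varphi-\varphi'|\leq\varphi''$ and $\int\varphi''\leq\epsilon$. By equidistribution, $\Exp_t\sum_{g\in u_t\Gamma}\varphi''(g)=\int\varphi''$. So replacing $\varphi$ by $\varphi'$ costs at most $\epsilon$, and \eqref{EqLift} follows.
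\end{proof}

\section{Separation of major and minor arcs}\label{SecSep}

From now on we fix $G,\Gamma,\xi$, the forms $L_i$, and the pair $(\varphi,c)$. Implied constants may depend on these data. Until Section \ref{SecFinal}, the $f_i$ are arbitrary $1$-bounded functions.

For $d\in\bN$, define the dilated correlation
\begin{equation}\label{EqCd}
C_d=\Exp_t\sum_{g\in u_t\delta_d\Gamma}\varphi(\delta_{1/d}g)\prod_if_i\big(\alpha_it-L_i\pi(g)+dc_i\big).
\end{equation}
Substitute $\delta_dg$ for $g$ and $dt$ for $t$. By \eqref{EqTwoPar} and the dilation invariance of $\Exp_t$,
\begin{equation}\label{EqDilate}
C_d=\Exp_t\sum_{g\in u_t\Gamma}\varphi(g)\prod_if_i(dn_i),\qquad n_i=\alpha_it-L_i\pi(g)+c_i.
\end{equation}

The set $u_t\Gamma$ is a union of $d^D$ cosets of $\delta_d\Gamma$, and \eqref{EqCd} uses just one of them. The {\bf major arc term} is the average over all of them:
\begin{equation}\label{EqPhi}
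\Phi(d)=C(\varphi_d,dc),\qquad\varphi_d=d^{-D}\varphi\circ\delta_{1/d}.
\end{equation}
The {\bf minor arc term} is $C_d-\Phi(d)$. Each coset contributes $O(1)$ non-zero terms, so $C_d$ and $\Phi(d)$ are bounded uniformly in $d$. Note that $\Phi(1)=C(\varphi,c)$.

The non-abelian part of $G$ disappears from the major arc term. Define $\phi\in C_c^\infty(\bR^r)$ by $\phi(\pi(g))=\int_{G'}\varphi(gh)\,dh$.

\begin{lemma}\label{LemAbel}
We have
\begin{equation}\label{EqAbel}
\Phi(d)=\Exp_t\frac1{d^r}\sum_{v\in\bZ^r}\phi\Big(\frac{t\xi-v}d\Big)\prod_if_i\big(L_i(v)+dc_i\big)+O(d^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma'=\Gamma\cap G'$ and let $\cD'=\cD_2\times\cdots\times\cD_s$ be the part of $\cD$ in $G'$. For $v\in\bZ^r$, the points $g\in u_t\Gamma$ with $\pi(g)=t\xi-v$ form one coset of $\Gamma'$. On that coset $\alpha_it-L_i\pi(g)=L_i(v)$.

The lattice $\delta_{1/d}\Gamma'$ has the fundamental domain $\delta_{1/d}\cD'$, which has volume $d^{r-D}$ and lies within $O(1/d)$ of the identity. For $h$ in this domain, $\varphi(gh)=\varphi(g)+O(1/d)$ uniformly in $g$. Moreover, the part of any coset $gG'$ near the support of $\varphi$ has bounded volume. Hence, uniformly in $g$,
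$$d^{r-D}\sum_{\gamma\in\delta_{1/d}\Gamma'}\varphi(g\gamma)=\phi(\pi(g))+O(1/d).$$
Apply this to the image under $\delta_{1/d}$ of each coset above. Only $O(d^r)$ vectors $v$ contribute.
\end{proof}

\section{Major arc estimate}\label{SecMajor}

We give two estimates, one for each case of Theorem \ref{ThmMain}.

\begin{proposition}\label{PropMajor}
Assume \eqref{EqFree}, and assume that
\begin{equation}\label{EqShort}
\kappa(H):=\max_{0\leq j<M}\limsup_{N\to\infty}\frac1N\sum_{n\leq N}\Big|\frac1H\sum_{h\leq H}f_1\big(M(n+h)+j\big)\Big|\longrightarrow0
\end{equation}
as $H\to\infty$. Then $\Phi(d)\to0$ as $d\to\infty$.
\end{proposition}

\begin{proof}
Let $d>H$. In \eqref{EqAbel}, replace $v_1$ by $v_1+h$ and average over $h\in[H]$. This does not affect the factors with $i\geq2$, and it changes the weight $\phi$ by $O(H/d)$. Summing trivially over $v_2,\dots,v_r$, we get, for some constant $K$,
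$$|\Phi(d)|\ll\frac Hd+\frac1d\sum_{|l|\leq Kd}\Exp_t\Big|\frac1H\sum_{h\leq H}f_1\big(M(\fl{t\xi_1}+l+h)+dc_1\big)\Big|.$$
Here $\xi_1=\alpha_1/M>0$. By the affine invariance of $\Exp_t$, each mean on the right is at most $\kappa(H)$. Let $d\to\infty$ and then $H\to\infty$.
\end{proof}

\begin{proposition}\label{PropPrimes}
For every $\epsilon>0$ there is $R$ such that, for all $m\in\bN$,
$$\limsup_{N\to\infty}\Big|\frac1N\sum_{d\leq N}(\Lambda-\Lambda_R)(d)\,\Phi(md)\Big|\leq\epsilon.$$
\end{proposition}

\begin{proof}
By dyadic decomposition, it suffices to treat $d\in(P,2P]$ with $P$ large. Put $\theta=(\Lambda-\Lambda_R)1_{(P,2P]}$. Once $P$ is large in terms of $R$, we have $\sum_d|\theta(d)|\ll P$ with an absolute constant. By Lemma \ref{LemAbel}, it is enough to bound, uniformly in $t$ and $m$,
$$\Sigma=\frac1P\sum_{d\in\bZ}\sum_{v\in\bZ^r}\theta(d)\,W(d,v)\prod_if_i\big(L_i(v)+mdc_i\big).$$
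Here
$$W(d,v)=(mP)^{-r}\,W_0\Big(\frac dP,\frac{t\xi-v}{mP}\Big),$$
where $W_0$ is a fixed smooth function of compact support with $W_0(u,x)=u^{-r}\phi(x/u)$ for $1\leq u\leq2$.

Since $L_i\neq0$, there are $Q\in\bN$ and $v^{(1)},\dots,v^{(k)}\in\bZ^r$ with $L_i(v^{(i)})=-Qc_i$. Let $0<\eta<1$ and $H=\fl{\eta P}$. For $h\in[H]^k$, put $|h|=h_1+\cdots+h_k$ and shift
$$(d,v)\longmapsto\Big(d+Q|h|,\ v+m\sum_ih_iv^{(i)}\Big).$$
After the shift, the $i$-th factor does not depend on $h_i$. The weight $W$ changes by $O(\eta(mP)^{-r})$, and for each $d$ this concerns $O((mP)^r)$ values of $v$. So restoring the unshifted weight costs $O(\eta)$.

Now average over $h$ and apply the Cauchy--Schwarz inequality once in each $h_i$; this is the box norm inequality of \cite[Appendix B]{GT10}. It removes all the $f_i$. Since $\sum_v|W(d,v)|\ll1$, and $W$ vanishes unless $|d|\ll P$, H\"older's inequality gives
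$$|\Sigma|\ll\eta+\Big(\frac1P\Exp_{h,h'\in[H]^k}\sum_{d\in\bZ}\Delta_{Q(h'-h)}\theta(d)\Big)^{1/2^k}.$$
Each value of $Q(h'-h)$ has probability at most $H^{-k}$, and $\Delta_l\theta=0$ unless all $|l_i|\leq P$. Another application of Cauchy--Schwarz bounds the average over $h,h'$ by
$$H^{-k}(2P+1)^{k/2}\Big(\sum_{l\in\bZ^k}\Big|\sum_d\Delta_l\theta(d)\Big|^2\Big)^{1/2}=H^{-k}(2P+1)^{k/2}\|\theta\|_{(k+1)}^{2^k}.$$
Therefore
$$|\Sigma|\ll\eta+\eta^{-1}P^{-(k+2)/2^{k+1}}\|\theta\|_{(k+1)},$$
with a constant independent of $t$, $m$, $R$ and $\eta$. Choose $\eta$ small, and then choose $R$ by Theorem \ref{ThmGTZ}.
\end{proof}

\section{Minor arc estimate}\label{SecMinor}

\begin{proposition}\label{PropMinor}
For all $1$-bounded functions $f_1,\dots,f_k$,
$$\lim_{P\to\infty}\Exp\nolimits^{\log}_{p\leq P}\big|C_p-\Phi(p)\big|=0.$$
\end{proposition}

\begin{proof}
Changing each $f_i$ by at most $\epsilon$ changes $C_p$ and $\Phi(p)$ by $O(\epsilon)$, uniformly in $p$. So we may assume that the $f_i$ take values in a finite set $A$. Under this assumption we prove the stronger statement
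\begin{equation}\label{EqSummable}\sum_p\frac{|C_p-\Phi(p)|^2}p<\infty,\end{equation}
which implies the proposition by Cauchy--Schwarz.

\smallskip
\emph{Step 1: a measure preserving system.}
Let $\Omega=\widehat Y\times(A^\bZ)^k$, with points $(y,(y_p)_p,x)$. Define $\omega_t\in\Omega$ by
$$y=u_t\Gamma,\qquad y_p=u_t\delta_p\Gamma,\qquad x_i(l)=f_i(\fl{\alpha_it}+l).$$
Let $\nu$ be the probability measure with $\int B\,d\nu=\Exp_tB(\omega_t)$ for all $B\in C(\Omega)$. Its projection to $\widehat Y$ is described by Lemma \ref{LemIndep}. Hence the same identity holds for every bounded Borel function $B$ that is continuous at all points whose coordinate $y$ lies outside a fixed Haar null set.

The function $\tau_i(y)=\{L_i\pi(y)\}$ is well defined on $G/\Gamma$, and $\tau_i(u_t\Gamma)=\{\alpha_it\}$. Let $S:\Omega\to\Omega$ act on $\widehat Y$ as translation by $u_1$, and shift each $x_i$ by $\fl{\alpha_i+\tau_i(y)}$ places. Then $S$ is invertible and $S\omega_t=\omega_{t+1}$. It is continuous outside a null set of values of $y$, so it preserves $\nu$.

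Regarding $y_p$ as a subset of $G$, put
$$B_p(y_p,x)=\sum_{g\in y_p}\varphi(\delta_{1/p}g)\prod_ix_i\big(pc_i-\fl{L_i\pi(g)}\big).$$
These functions are bounded uniformly in $p$, and their discontinuities are of the kind just allowed. They involve only the entries $x_i(l)$ with $|l|\ll p$. For $g\in u_t\Gamma$, the integer $\alpha_it-L_i\pi(g)$ equals $\fl{\alpha_it}-\fl{L_i\pi(g)}$. Thus \eqref{EqCd} and \eqref{EqPhi} read
\begin{equation}\label{EqInt}
C_p=\int B_p(y_p,x)\,d\nu,\qquad\Phi(p)=\int p^{-D}\sum_{y'\text{ over }y}B_p(y',x)\,d\nu,
\end{equation}
where $y'$ runs over the fiber of $G/\delta_p\Gamma$ above $y$.

\smallskip
\emph{Step 2: entropy decrement.}
Let $\cZ_j$ be the $\sigma$-algebra generated by $y$ and the $y_p$ with $p\leq2^j$. It is $S$-invariant. Let $\cX$ be the finite partition of $\Omega$ by the values $x_i(l)$ with $i\leq k$ and $0\leq l\leq\alpha_i+1$. For a large constant $K\in\bN$, put
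$$\cX_j=\bigvee_{-K2^j\leq h<K2^j}S^{-h}\cX.$$
The map $S^h$ shifts $x_i$ by $\fl{\alpha_ih+\tau_i(y)}$ places. So, if $K$ is large enough, $y$ and $\cX_j$ determine all the entries of $x$ that occur in $B_p$ for $p\leq2^{j+1}$.

Write $\Ent$ for conditional entropy with respect to $\nu$, and let
$$\sigma_j=2^{-j}\Ent(\cX_j\mid\cZ_j)\in[0,\infty).$$
The partition $\cX_{j+1}$ is the join of two translates of $\cX_j$. As $\cZ_{j+1}$ is invariant, $\Ent(\cX_{j+1}\mid\cZ_{j+1})\leq2\Ent(\cX_j\mid\cZ_{j+1})$. Hence
\begin{equation}\label{EqDecrement}
I_j:=\Ent(\cX_j\mid\cZ_j)-\Ent(\cX_j\mid\cZ_{j+1})\leq2^j(\sigma_j-\sigma_{j+1}).
\end{equation}

\smallskip
\emph{Step 3: individual primes.}
Label the points of each fiber in a Borel manner, so that $y_p$ is given by $y$ and a label $\zeta_p\in[p^D]$. Let $\zeta$ be the tuple of the $\zeta_p$ with $2^j<p\leq2^{j+1}$. Given $\cZ_j$, these labels are independent and uniform, by Lemma \ref{LemIndep}. Put
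$$J_p=\log p^D-\Ent(\zeta_p\mid\cX_j\vee\cZ_j).$$
Subadditivity of entropy and the symmetry of mutual information give
$$\sum_{2^j<p\leq2^{j+1}}J_p\leq\Ent(\zeta\mid\cZ_j)-\Ent(\zeta\mid\cX_j\vee\cZ_j)=I_j.$$

Condition on $\cX_j\vee\cZ_j$. Then $B_p$ becomes a bounded function of $\zeta_p$ alone. The first integral in \eqref{EqInt} averages it against the conditional law of $\zeta_p$, and the second against the uniform law. The mean relative entropy of the former law with respect to the latter is $J_p$. By the inequalities of Pinsker and Jensen, $|C_p-\Phi(p)|^2\ll J_p$. With \eqref{EqDecrement}, we obtain
$$\sum_{2^j<p\leq2^{j+1}}\frac{|C_p-\Phi(p)|^2}p\ll2^{-j}I_j\leq\sigma_j-\sigma_{j+1}.$$
Summing over $j\geq0$ proves \eqref{EqSummable}.
\end{proof}

\section{Proof of the main theorems}\label{SecFinal}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Split $\bZ$ into the finitely many level sets of $n\mapsto(a_i(n)-\fl{\alpha_in})_{i\leq k}$, and approximate their indicators by Lemma \ref{LemBL}. Products of nilsequences are nilsequences, so it suffices to prove \eqref{EqLift} for an arbitrary nilsequence $w$. By Proposition \ref{PropLift}, we must show that $\Phi(1)=C(\varphi,c)=0$ for all $\varphi$ and $c$.

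If $\sum_p(1-|f_i(p)|)/p=\infty$ for some $i$, then $|f_i|$ has mean value zero by Wirsing's theorem, and $\Phi(1)=0$. So, writing $f(p)=f_1(p)\cdots f_k(p)$, we may assume that
\begin{equation}\label{EqUnimod}\lim_{P\to\infty}\Exp\nolimits^{\log}_{p\leq P}|f(p)|=1.\end{equation}

In \eqref{EqDilate} with $d=p$, we have $f_i(pn_i)=f_i(p)f_i(n_i)$ unless $p\mid n_i$. Since $n_i=\alpha_it+O(1)$, the exceptional $t$ have density $O(1/p)$. Thus $C_p=f(p)\Phi(1)+O(1/p)$. Combine this with Proposition \ref{PropMinor}. Both apply equally to the pair $(\varphi_m,mc)$, whose major arc term at $p$ is $\Phi(mp)$. Hence
\begin{equation}\label{EqKey}
\lim_{P\to\infty}\Exp\nolimits^{\log}_{p\leq P}\big|f(p)\Phi(m)-\Phi(mp)\big|=0\qquad\text{for every }m\in\bN.
\end{equation}

\smallskip
\emph{Case (i).}
We may assume \eqref{EqFree}. Expanding the indicator of a residue class modulo $M$ into additive characters, we see that Theorem \ref{ThmMRT} implies \eqref{EqShort}. So $\Phi(p)\to0$ by Proposition \ref{PropMajor}. Now \eqref{EqKey} with $m=1$ and \eqref{EqUnimod} give $\Phi(1)=0$.

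\smallskip
\emph{Case (ii).}
Here $f(p)=z$, and $|z|=1$ by \eqref{EqUnimod}. Consider the mean
$$\cL_dA(d)=\lim_{N\to\cU}\frac1{\log\log N}\sum_{2\leq d\leq N}\frac{A(d)}{d\log d}.$$
It assigns to a periodic function its usual average. For bounded $A$, it satisfies $\cL_dA(qd)=\cL_d\,q1_{q\mid d}A(d)$. By \eqref{EqKey} and Mertens' theorem, $\cL_d\Lambda(d)\Phi(md)=z\Phi(m)$.

Fix $\epsilon>0$ and take $R$ from Proposition \ref{PropPrimes}. Partial summation gives
\begin{equation}\label{EqRough}\big|z\Phi(m)-\cL_d\Lambda_R(d)\Phi(md)\big|\leq\epsilon\qquad\text{for every }m\in\bN.\end{equation}
For a prime $q\geq R$ we have $\Lambda_R(qd)=\Lambda_R(d)$, so
$$\cL_d\Lambda_R(d)\Phi(qd)=\cL_d\,q1_{q\mid d}\Lambda_R(d)\Phi(d).$$
Put $\ell=\sum_{R\leq q\leq P}1/q$. The conditions $q\mid d$ are independent under $\cL$, and therefore
$$\cL_d\Big|\frac1\ell\sum_{R\leq q\leq P}1_{q\mid d}-1\Big|^2\leq\frac1\ell.$$
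Average \eqref{EqRough} over $m=q\in[R,P]$ with weights $1/q$, and let $P\to\infty$. The average of $\Phi(q)$ tends to $z\Phi(1)$ by \eqref{EqKey}. Since $\Lambda_R\Phi$ is bounded, we obtain
$$\big|z^2\Phi(1)-\cL_d\Lambda_R(d)\Phi(d)\big|\leq\epsilon.$$
Comparison with \eqref{EqRough} for $m=1$ yields $|z^2-z|\,|\Phi(1)|\leq2\epsilon$. As $z\notin\{0,1\}$ and $\epsilon$ is arbitrary, $\Phi(1)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorConj}]
If some $f_i$ is non-pretentious, then $\mathfrak m(f_i)=0$ by Theorem \ref{ThmMRT}. After reordering, Theorem \ref{ThmMain}(i) shows that the correlation also tends to $0$.

Suppose that no $f_i$ is non-pretentious. Since $f_i$ is real, \cite[Lemma C.1]{MRT15} shows that there is a real Dirichlet character $\chi_i$ with $\sum_p(1-f_i(p)\chi_i(p))/p<\infty$. By the theorem of Daboussi and Delange \cite{DD82}, $f_i$ is then limit periodic: for every $\epsilon>0$ there is a periodic $f_i'$ with
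$$\limsup_N\frac1N\sum_{n\leq N}|f_i(n)-f_i'(n)|\leq\epsilon.$$
We may take $f'_i$ with values in $[-1,1]$. The sequence $\fl{\alpha_in}$ takes each value $O(1)$ times, so replacing the $f_i$ by the $f_i'$ changes both sides of the conjecture by $O(\epsilon)$. Let $Q$ be a common period. By Weyl's theorem, $(\alpha_in/Q)_{i\leq k}$ is equidistributed in $\bR^k/\bZ^k$. Hence $(\fl{\alpha_in})_{i\leq k}$ is equidistributed modulo $Q$, and the conjectured identity holds for the $f_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDickman}]
Put $\beta(n)=\log P^+(n)/\log n$ for $n\geq2$, and $\beta(1)=0$. Let $\varrho$ be the probability measure on $[0,1]$ with distribution function $\rho(1/\theta)$. It has no atoms. Both assertions therefore follow if $(\beta(\fl{\alpha_in}))_{i\leq k}$ has logarithmic limiting distribution $\varrho^{\otimes k}$.

By induction on $k$, it suffices to prove that $\prod_if_i(\fl{\alpha_in})$ has logarithmic mean zero when $f_i=F_i\circ\beta$, each $F_i$ is continuous and $1$-bounded, and $\int F_1\,d\varrho=0$. Apply Proposition \ref{PropLift} with $w=1$ and $M=1$. For fixed $p$, we have $f_i(pn)-f_i(n)\to0$ as $n\to\infty$. So $C_p=\Phi(1)$ by \eqref{EqDilate}.

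On $(X,3X]$, the function $f_1$ is uniformly close to a linear combination of the multiplicative functions $1_{P^+(n)\leq X^\theta}$. The coefficients and the exponents $\theta$ depend only on $F_1$ and on the accuracy. By Dickman's theorem, the mean of $1_{P^+(n)\leq X^\theta}$ on $(X,2X]$ tends to $\rho(1/\theta)$. Theorem \ref{ThmMR} and $\int F_1\,d\varrho=0$ now give \eqref{EqShort} with $M=1$.

Thus $\Phi(p)\to0$ by Proposition \ref{PropMajor}, and Proposition \ref{PropMinor} shows that $\Phi(1)=0$. This holds for all $\varphi$ and $c$, so \eqref{EqLift} follows.
\end{proof}

\end{document}
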